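\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\def\bP{\mathbb P}
\def\bF{\mathbb F}
\def\bZ{\mathbb Z}
\def\bG{\mathbb G}
\def\fA{\mathfrak A}
\def\fC{\mathfrak C}
\def\fD{\mathfrak D}
\def\fS{\mathfrak S}
\def\bd{\mathbf d}
\def\PGL{\mathsf{PGL}}
\def\GL{\mathsf{GL}}
\def\Cr{\mathrm{Cr}}
\def\Pic{\mathrm{Pic}}
\def\Aut{\mathrm{Aut}}
\def\Burn{\mathrm{Burn}}
\def\inc{\mathrm{inc}}
\def\rk{\mathrm{rk}\,}

\begin{document}

\title[Actions on conic bundles]{Conjugacy classes of actions on conic bundles\\ in the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

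\begin{abstract}
We classify actions of finite groups on rational conic bundles, up to conjugation in the Cremona group. Together with known results on del Pezzo surfaces, this completes the birational classification of actions of finite groups on rational surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Cr_2$ be the plane Cremona group over an algebraically closed field $k$ of characteristic zero. Every embedding of a finite group $G$ into $\Cr_2$ comes from a regular action on a surface $X$ of one of two kinds:
\begin{itemize}
\item a del Pezzo surface with $\rk\Pic(X)^G=1$,
\item a conic bundle $X\to\bP^1$ with $\rk\Pic(X)^G=2$.
\end{itemize}
Dolgachev and Iskovskikh described the groups that occur. In \cite[Section 9]{DI} they asked for the conjugacy classes, and for the varieties that parametrize them.

Cheltsov, Tschinkel and Zhang solved this problem for $X=\bP^2$ in \cite{CTZ25}. Their Theorem 1.1 says that two nonabelian intransitive linear actions are conjugate exactly when they have the same class
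$$
\inc(X)\in\Burn_2^{\inc}(G),
$$
the incompressible part of the Burnside invariant of \cite{KT}. In \cite{CTZ26} they treated the other del Pezzo surfaces and left the conic bundles aside. For conic bundles, earlier work covers cyclic groups \cite{BB,Bla11}, gives partial results on abelian groups \cite{Bla06}, provides equations \cite{Tsy}, and decides linearizability \cite{PSY}.

Here we treat all conic bundles. To a $G$-conic bundle $X\to B$ we attach a {\em datum}
$$
(N,\rho,C),
$$
where $N$ is the kernel of the action on $B$, the embedding $\rho:N\hookrightarrow\PGL_2$ is the action on a general fiber, and $C\to B/G$ is a Galois cover whose group is determined by $G$, $N$ and $\rho$. Every datum occurs, and the {\em degree} $K_X^2$ can be read off from it (Section~\ref{sect:base}). Two data of degree $4$ are related by a {\em flip} if they belong to the two conic bundles on one quartic del Pezzo $G$-surface. Our first main result, proved in Sections~\ref{sect:three} and \ref{sect:four}, is:

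\begin{theo}
\label{thm:low}
Let $X$ and $X'$ be $G$-conic bundles with $K_X^2\le4$. The two actions are conjugate in $\Cr_2$ if and only if their data are isomorphic or related by a flip.

A conjugacy class contains only one datum unless $K_X^2=4$ and $|G|$ divides $32$. It never contains more than three.
\end{theo}

In particular, the parameter spaces sought in \cite{DI} are, in this range, Hurwitz spaces of Galois covers of $\bP^1$, up to flips.

In higher degree we also use the Reichstein--Youssin determinants $\delta_A(X)$ of noncyclic abelian subgroups $A\subseteq G$. Our second main result is proved in Section~\ref{sect:five}, where the types {\bf (P)}, {\bf (Q)} and twists are defined.

\begin{theo}
\label{thm:high}
Let $X$ and $X'$ be $G$-conic bundles of degree at least $5$.
\begin{enumerate}
\item If $\inc(X)=0$, the actions are conjugate if and only if $\inc(X')=0$ and $\delta_A(X)=\delta_A(X')$ for all $A$.
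\item If $X$ has a $G$-invariant incompressible divisor, the actions are conjugate if and only if $\inc(X)=\inc(X')$.
\item In the remaining case, $X$ is birational to $\bP^2$ with $G=\fS_4$, or to a quadric of type {\bf (P)} or {\bf (Q)}. Two models falling in this case are birational if and only if they are isomorphic, or are of type {\bf (P)} and connected by a sequence of twists.
\end{enumerate}
\end{theo}

An action that is not birational to one on a conic bundle is covered by \cite{CTZ25,CTZ26}. We do not reprove those results. With them, Theorems~\ref{thm:low} and \ref{thm:high} classify all embeddings of finite groups into $\Cr_2$, up to conjugation.

As an application, we show in Section~\ref{sect:intran} that in \cite[Theorem 1.1]{CTZ25} only one of the two actions needs to be linear:

\begin{theo}
\label{thm:linear}
Let $\phi_1:G\hookrightarrow\PGL_3$ be a nonabelian intransitive action, and let $\phi_2:G\hookrightarrow\Cr_2$ be any embedding. Then $\phi_1$ and $\phi_2$ are conjugate in $\Cr_2$ if and only if their classes in $\Burn_2^{\inc}(G)$ are equal.
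\end{theo}

This criterion does not extend to arbitrary pairs of conic bundles, even if the determinants are added. It fails for $G=\fC_2^2$ (Example~\ref{exam:klein}) and for actions on $\bP^1\times\bP^1$ (Example~\ref{exam:product}). Arbitrarily many non-conjugate actions of one group can have all these invariants trivial (Example~\ref{exam:binary}).

The datum is found by Galois cohomology. This extends Beauville's classification of finite subgroups of $\PGL_2$ over a field \cite{Bea} to semilinear actions; for cyclic groups, Tsen's theorem was used to similar effect in \cite{Bla11}. Conic bundles with dihedral $N$ were described in \cite[Section 5]{DI} and \cite{Bla09}. The birational rigidity used in degree at most $2$ is classical \cite{Isk96,DI}. Conic bundles of degree $3$ also appear in the study of quartic del Pezzo surfaces in \cite{ST,CTZ26}. The conclusions for quadrics of type {\bf (Q)} are essentially contained in \cite{CTZ26}; we include short proofs.

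\section{Equivariant geometry of rational surfaces}

\subsection*{Conventions}
A $G$-surface is a smooth projective rational surface with a faithful action of $G$. All maps are equivariant, and automorphisms of $G$ are not allowed. Thus birational classes of $G$-surfaces are conjugacy classes of embeddings $G\hookrightarrow\Cr_2$. We write $\fC_n$ for the cyclic group of order $n$, $\fD_n$ for the dihedral group of order $2n$, and $G_x$ for the stabilizer of $x$.

A {\em $G$-conic bundle} is an equivariant conic bundle $\pi:X\to B\simeq\bP^1$ with $\rk\Pic(X)^G=2$. The components of each singular fiber are then exchanged by some element of $G$. The degree is $8-r$, where $r$ is the number of singular fibers. The {\em kernel} $N$ is the subgroup acting trivially on $B$. Every invariant pencil of rational curves gives rise to a $G$-conic bundle. A birational map is {\em fiberwise} if it covers an isomorphism of the bases.

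\subsection*{Sarkisov links}
We use the following facts from \cite{Isk79,Isk96} and \cite[Section 7]{DI}.
\begin{itemize}
\item[(S1)] A birational map between $G$-Mori fiber spaces is a composition of isomorphisms and links. A link either passes from one extremal contraction of a del Pezzo surface $Y$ with $\rk\Pic(Y)^G=2$ to the other, or is an elementary transformation of a conic bundle. The center of an elementary transformation is an orbit lying in smooth fibers, with at most one point in each; so it exists only if $N$ is cyclic. Fiberwise maps decompose into elementary transformations.
\item[(S2)] If $K_Y^2\le2$, the Geiser or Bertini involution of $Y$ commutes with $G$ and exchanges the two contractions.
\item[(S3)] There are no $G$-conic bundles of degree $7$. Those of degree $5$ or $6$ are del Pezzo surfaces.
\end{itemize}

\subsection*{Invariants}
A prime divisor on an equivariant model of $X$ is {\em incompressible} if its generic stabilizer $H$ is nontrivial, and either it is irrational or its stabilizer acts on it through a noncyclic group. Its symbol records $H$, this residual action, and the character of $H$ in the normal bundle. The class $\inc(X)$ is the formal sum of the symbols, taken up to conjugation, over all orbits of incompressible divisors; see \cite[Section 2]{CTZ25}.

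The stabilizer of a point $p$ acts cyclically on the exceptional curve over $p$ exactly when $G_p$ is abelian, and points on exceptional curves have abelian stabilizers. Hence an incompressible divisor is either
\begin{itemize}
\item a curve on $X$, or
\item the exceptional curve of the blowup of a point of $X$ whose stabilizer is nonabelian and contains a nontrivial scalar.
\end{itemize}

For a noncyclic abelian subgroup $A\subseteq G$, let $\delta_A(X)\subset\wedge^2A^\vee$ be the set of all $\pm\chi_1\wedge\chi_2$, where $\chi_1,\chi_2$ are the tangent weights at an $A$-fixed point. It is empty if there is no such point. It is unchanged by blowups, hence a birational invariant. Two generating pairs of $A^\vee$ are $\GL_2(\bZ)$-equivalent if and only if their wedge products agree up to sign \cite{RY}.

\section{Fiberwise classification}
\label{sect:base}

Let $N\subseteq G$ be a normal subgroup and $\rho:N\hookrightarrow\PGL_2$ an embedding; we fix one $\rho$ in each conjugacy class. Let $Z$ be the centralizer of $\rho(N)$, and put
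$$
E=\{(g,a)\in G\times\PGL_2:\ a\rho(x)a^{-1}=\rho(gxg^{-1})\ \text{ for all }x\in N\}.
$$
We call $\rho$ {\em admissible} if $E\to G$ is surjective. The graph of $\rho$ is a normal subgroup of $E$, which we identify with $N$. For admissible $\rho$, the finite group $\Lambda=\pi_0(E/N)$ is an extension
$$
1\to\pi_0(Z)\to\Lambda\to G/N\to1.
$$

A {\em datum} is a triple $(N,\rho,C)$ with $\rho$ admissible. Here $C$ is a smooth projective curve, possibly disconnected, with an action of $\Lambda$ that is free on a dense open subset, such that
$$
B:=C/\pi_0(Z)\simeq\bP^1.
$$
Two data are isomorphic if they have the same $N$ and $\rho$, and the $\Lambda$-curves are isomorphic.

\begin{theo}
\label{thm:base}
Fiberwise birational classes of $G$-conic bundles correspond bijectively to isomorphism classes of data.
\end{theo}

\begin{proof}
Let $X\to B$ have kernel $N$. Choose an invariant dense open $U\subset B$ on which $G/N$ acts freely and over which the fibers are smooth. The group $N$ acts faithfully on these fibers. Homomorphisms $N\to\PGL_2$ are rigid up to conjugation, so the action on all of these fibers is given by a single $\rho$, which is admissible. The variety
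$$
P=\{(b,\varphi):\ b\in U,\ \ \varphi:(\bP^1,\rho)\stackrel{\sim}{\longrightarrow}X_b\ \text{ is $N$-equivariant}\}
$$
is a $Z$-torsor over $U$. The group $E$ acts on it by
$$
(g,a)\cdot(b,\varphi)=(gb,\ g\circ\varphi\circ a^{-1}),
$$
and $N$ acts trivially. So $P\to U/G$ is a torsor under $E/N$.

Conversely, an $E/N$-torsor $P$ over a curve, with $P/Z$ irreducible, gives a $\bP^1$-bundle $(P\times\bP^1)/Z\to P/Z$ with a faithful action of $E/Z=G$. The two constructions are inverse to each other, via $(\varphi,y)\mapsto\varphi(y)$. We are therefore classifying function fields $F$ of curves, together with an element of $H^1(F,E/N)$ whose associated $G/N$-cover is birational to $\bP^1$.

By Tsen's theorem, $F$ has dimension at most $1$. Over a perfect field of dimension at most $1$, the map $H^1(F,L)\to H^1(F,\pi_0(L))$ is bijective for every linear algebraic group $L$ \cite[III.2.4, Corollary 3]{Ser}. So $P$ is determined by the $\Lambda$-torsor $P/Z^\circ$, and every $\Lambda$-torsor occurs. The curve $C$ is the compactification of $P/Z^\circ$.
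\end{proof}

The {\em fixed curve} of $1\ne x\in N$ is the one-dimensional part of its fixed locus. It is a smooth double cover of $B$, and it is associated with $P$ through the action of $Z$ on the two fixed points of $\rho(x)$. This gives the following table.
$$
\begin{array}{l|l|l}
N&Z&C\\ \hline
1&\PGL_2&B\\
\fC_2&\bG_m\rtimes\fC_2&\text{the fixed curve of $N$, with }\Lambda=G/N\times\fC_2\\
\fC_n,\ n\ge3&\bG_m&B\\
\fC_2^2&\fC_2^2&\text{an $N$-cover of $B$; the fixed curve of $x$ is }C/\langle x\rangle\\
\fD_n,\ n\ge3&\fC_2&\text{the fixed curve of any reflection}\\
\fA_4,\ \fS_4,\ \fA_5&1&B
\end{array}
$$

\begin{rema}
By the Riemann existence theorem, $C\to C/\Lambda\simeq\bP^1$ is described by its branch points and a tuple in $\Lambda$ with product $1$. Data with $n\ge3$ branch points and a given type of monodromy thus form a Hurwitz space of dimension $n-3$.
\end{rema}

Next, we locate the singular fibers.

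\begin{lemm}
\label{lemm:sing}
The fiber over $b\in B$ is singular if and only if one of the following holds:
\begin{itemize}
\item[(i)] $C\to B$ is ramified over $b$;
\item[(ii)] $N\ne1$ is cyclic, its fixed curve has two points over $b$, and an element $g$ generating $G_b/N$ exchanges them and satisfies $g^e\ne1$, where $e=|G_b/N|$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $K=k((t))$ be the completion of $k(B)$ at $b$. The group $G_b$ acts on the Bruhat--Tits tree of the generic fiber over $K$. Its vertices are the smooth models over $k[[t]]$, and its edges are the regular models whose special fiber is a pair of lines. If $X_b$ is singular, $G_b$ inverts an edge and fixes no vertex. So $X_b$ is smooth exactly when $G_b$ fixes a vertex. In that case $P$ extends over $b$, and $C\to B$ is unramified there.

Assume now that $C\to B$ is unramified over $b$. If $N=1$, then $X$ is fiberwise birational to $B\times\bP^1$ by Theorem~\ref{thm:base}, so a vertex is fixed. If $N\ne1$, then $P$ has a $K$-point, that is, there is a fiber coordinate $z$ in which $N$ acts through $\rho$. A noncyclic $N$ fixes the vertex of $z$ and none of its neighbors. This vertex is then the only $N$-fixed one, so it is fixed by $G_b$.

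Let $N$ be cyclic, acting on $z$ by multiplication. Its fixed vertices form the line of coordinates $t^jz$, $j\in\bZ$. If $g$ preserves $z=0$, then $G_b$ fixes this line pointwise. Otherwise $e$ is even, and we may write
$$
g^*t=\zeta_et,\qquad g^*z=t^ju(t)/z,\qquad u(0)\ne0.
$$
A vertex is fixed if and only if $j$ is even. The element $g^e\in N$ multiplies $z$ by a constant, and evaluating at $t=0$ shows that this constant is $\zeta_e^{je/2}=(-1)^j$.
\end{proof}

\begin{coro}
\label{coro:r}
The number $r$ of singular fibers has the following properties.
\begin{enumerate}
\item If $N=1,\fA_4,\fS_4,\fA_5$, then $r=0$. If $N=\fD_n$ with $n\ge3$, then $r$ is the number of branch points of $C\to B$, and is even.
\item Let $N=\fC_2^2$, and let $a_1,a_2,a_3$ count the branch points of $C\to B$ with each of the three inertia groups. Then $r=a_1+a_2+a_3$, and the $a_i$ have the same parity. The three fixed curves have $a_i+a_j$ branch points, $i<j$.
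\item Let $N\ne1$ be cyclic, with fixed curve a union of two sections; this is automatic if $|N|\ge3$. If $r>0$, then $|N|$ and $r$ are even, and the sections are exchanged by $G$ and have self-intersection $-r/2$. If $G/N$ is cyclic, then $r\le2$.
\item Let $N=\fC_2$, with $C$ irreducible and rational. Then $r=2$, unless $G\simeq\fC_m\rtimes\fC_4$ is binary dihedral with $m\ge1$ odd. In that case $r=2+m$.
\end{enumerate}
\end{coro}

\begin{proof}
Parts (1) and (2) follow from Lemma~\ref{lemm:sing} and the table.

In (3), all singular fibers are of type (ii), which gives the claims on $|N|$ and on cyclic $G/N$. The sections $S_0,S_\infty$ are disjoint and their union is invariant, so they meet different components of each singular fiber. Contracting the components that meet $S_\infty$ gives $S_0^2+S_\infty^2=-r$.

In (4), the group $G/N\times\fC_2$ acts faithfully on $C\simeq\bP^1$. So $G/N$ is cyclic of odd order, or dihedral of order $2m$ with $m\ge1$ odd. There are two branch points. In the dihedral case, each of the $m$ reflections has two fixed points on $B$, and exchanges the two preimages in $C$ of exactly one of them. These $m$ points are of type (ii) precisely when reflections lift to elements of order $4$ in $G$.
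\end{proof}

\section{Degree at most three}
\label{sect:three}

In degree at most $2$, Theorem~\ref{thm:low} follows from Theorem~\ref{thm:base}: by (S1) and (S2), every link leads to a conic bundle with the same datum.

\begin{exam}
\label{exam:binary}
Let $G$ be binary dihedral of order $4m$, with $m\ge3$ odd, and let $N$ be its center. For a faithful action of $G/N=\fD_m$ on $B=\bP^1$, take $C=B\sqcup B$, with reflections exchanging the two copies. By Lemma~\ref{lemm:sing}, the degree is $8-2m\le2$. The actions on $B$ give $\varphi(m)/2$ data, where $\varphi$ is Euler's function, and hence as many non-conjugate embeddings of $G$.

All points, all fibers, and the two fixed sections have cyclic stabilizers, so $\inc(X)=0$. There are no determinants, as $G$ has no noncyclic abelian subgroups. Conic bundles of this kind were studied in \cite{Pro}.
\end{exam}

\begin{lemm}
\label{lemm:three}
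A datum of degree $3$ is one of the following:
\begin{itemize}
\item[(a)] $G\simeq\fC_3\rtimes\fC_4$, $N\simeq\fC_2$, and $C$ is rational. There is only one such datum.
\item[(b)] $G\simeq\fC_8$, $N\simeq\fC_2$, and $C$ has genus one. The datum is determined by the action of $G$ on $C$.
\item[(c)] $N\simeq\fC_2^2$, and exactly two involutions in $N$ fix curves of genus one.
\end{itemize}
\end{lemm}

\begin{proof}
We have $r=5$. By Corollary~\ref{coro:r}, either $N\simeq\fC_2^2$ and the $a_i$ are $1,1,3$, which is (c), or $N\simeq\fC_2$ and $C$ is irreducible of genus at most one. If $C$ is rational, we get (a); uniqueness holds because $\fS_3\times\fC_2$ has only one faithful action on $\bP^1$.

Let $C$ have genus one. There is a single point $b$ of type (ii), so $G$ fixes $b$, and $G=\langle g\rangle$ has order $2e$ with $e$ even. Since $g$ permutes the four branch points, $e\in\{2,4\}$ and the other fixed point $b'\in B$ of $g$ is not a branch point. The fiber over $b'$ is smooth, so $g$ fixes both points of $C$ over $b'$. It has no other fixed points on $C$. An involution of $C$ has $0$ or $4$ fixed points, so $e=4$. The two fixed points of $g$ form a fiber of $C\to B$, and thus determine the covering involution.
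\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low} in degree $3$]
Apart from elementary transformations, a link starting at a conic bundle of degree $3$ with fiber class $f$ contracts the line $-K-f$. It ends at a quartic del Pezzo surface $S$ with $\rk\Pic(S)^G=1$. By (S2), a link starting at $S$ either returns to $S$, or blows up a fixed point and ends at a conic bundle of degree $3$. It suffices to show that the blowups of two such points $p,p'\in S$ have isomorphic data.

The group $G$ determines the case in Lemma~\ref{lemm:three}. In case (a) there is nothing to prove. In case (b), the curve $C$ with its $G$-action is a birational invariant. In case (c), write
$$
S=\Big\{\sum_{i=1}^5x_i^2=\sum_{i=1}^5\lambda_ix_i^2=0\Big\}\subset\bP^4.
$$
A curve of genus one on $S$ does not lie in a plane, so an involution fixing it is a reflection of $\bP^4$. The pencil of quadrics restricts injectively to the fixed hyperplane, so the reflection preserves each quadric, and changes the sign of one coordinate. We may thus assume that $N$ is generated by the sign changes of $x_1$ and $x_2$.

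The fixed locus of $N$ in $S$ consists of the four points with $x_1=x_2=0$. The group $V$ of even sign changes of $x_3,x_4,x_5$ acts simply transitively on them, and is normalized by $G$. The unique element of $V$ sending $p$ to $p'$ therefore commutes with $G$. So the two blowups are isomorphic.
\end{proof}

\section{Degree four}
\label{sect:four}

Let $\pi:X\to B$ be a $G$-conic bundle of degree $4$, with fiber class $f$, and assume that $X$ is a del Pezzo surface. Then $-K_X-f$ defines a second conic bundle $\pi':X\to B'$. The map $X\to B\times B'$ is a double cover, branched along a smooth curve $\Gamma$ of bidegree $(2,2)$. Let $\sigma$ be the covering involution, and let
$$
D\ne D'\in\Pic^2(\Gamma)
$$
be the classes of the two projections. Conversely, any such triple $(\Gamma,D,D')$ defines a quartic del Pezzo surface. The automorphisms of $X$ preserving both pencils form a central extension of $\Aut(\Gamma,D,D')$ by $\langle\sigma\rangle$. We write $\iota_L$ for the involution of $\Gamma$ defined by $L\in\Pic^2(\Gamma)$.

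\begin{lemm}
\label{lemm:lifts}
Suppose that $\iota_L$ preserves $D$ and $D'$.
\begin{enumerate}
\item The lifts of $\iota_L$ to $X$ have order $2$ if $L\in\{D,D'\}$, and order $4$ otherwise.
\item Let $L=D$. The lifts fix only rational curves. For $h\in\Aut(\Gamma,D,D')$, the commutator of lifts of $h$ and $\iota_D$ equals $\sigma$ if and only if $h$ exchanges the two fixed points of $\iota_D$ on $B'$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $L=D$, we can write $X$ as $u^2=a(x)y_0^2+b(x)y_1^2$, with lifts $(y_1,u)\mapsto(-y_1,\pm u)$. These are involutions. One fixes the conic $y_1=0$ pointwise, and the other the conic $y_0=0$. This proves (2), and (1) for $L\in\{D,D'\}$.

For other $L$, the involution acts nontrivially on both factors. At a fixed point on $\Gamma$, it acts by $-1$ on the tangent space of $B\times B'$. Its lifts then act by $\pm\sqrt{-1}$ in the direction normal to the ramification curve.
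\end{proof}

\begin{lemm}
The group $G$ contains $\sigma$.
\end{lemm}

\begin{proof}
Since $r=4$, we have $N\ne1$. The image of $N$ in $\Aut(\Gamma)$ lies in $\langle\iota_D\rangle$. If $\sigma\notin G$, then $N$ is generated by a lift of $\iota_D$, which has order $2$ and fixes only rational curves. Its fixed curve is reducible by Corollary~\ref{coro:r}(4), as $r=4$. By Corollary~\ref{coro:r}(3), it consists of $(-2)$-curves, which is impossible on a del Pezzo surface.
\end{proof}

Put $H=G/\langle\sigma\rangle\subset\Aut(\Gamma)$. If $\iota_D\in H$, then $N\simeq\fC_2^2$. Otherwise $N=\langle\sigma\rangle$, and the datum of $\pi$ is $\Gamma$ with the action of $H\times\langle\iota_D\rangle$.

Let $\mu$ be the order of the image of $H$ in the automorphism group of the elliptic curve $\Pic^0(\Gamma)$. This image fixes $D-D'\ne0$, so $\mu\le4$. Translations in $H$ preserve $D$, so they have order at most $2$. Hence $|G|$ divides $8\mu$.

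\begin{prop}
\label{prop:flip}
If $\mu$ is odd, the data of $\pi$ and $\pi'$ are isomorphic. If $\mu$ is even, any two flips $\bd_1,\bd_2$ of the datum $\bd$ of $\pi$ are isomorphic, unless $G\simeq\fC_4$. In that case they are isomorphic or related by a flip, and the conjugacy class contains at most three data.
\end{prop}

\begin{proof}
For odd $\mu$, the group $H$ contains neither $\iota_D$ nor $\iota_{D'}$. The group $\Pic^0(\Gamma)^H$ is $\Pic^0(\Gamma)$ or $\bZ/3$, so it contains an element $x$ with $2x=D'-D$. Translation by $x$ commutes with $H$ and carries $D$ to $D'$. It is an isomorphism of data.

Let $\mu$ be even, and let $X_1,X_2$ be quartic del Pezzo surfaces realizing the two flips. If $N\simeq\fC_2^2$, there are no elementary transformations, so $X_1\simeq X_2$ as conic bundles and $\bd_1\simeq\bd_2$. Assume that $N=\langle\sigma\rangle$. Then $X_i$ is given by $(\Gamma,D,D_i')$, with the same $\Gamma$, $D$ and $H$, and $\iota_D\notin H$.

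{\em We first compare $D_1'$ and $D_2'$.} If $\mu=4$, there are only two $H$-invariant classes of degree $2$, so $D_1'=D_2'$. If $\mu=2$, there are four. The group $H$ is then elementary abelian and contains $\iota_L$ for exactly $|H|/2$ of these classes $L$; in particular, $|H|\le4$. We apply Lemma~\ref{lemm:lifts}(1).
\begin{itemize}
\item If some $\iota_L\in H$ lifts to an involution in $G$, then $D_1'=D_2'=L$.
\item If not, and $|H|=4$, then three of the four classes are excluded, so $D_1'=D_2'$.
\item If not, and $|H|=2$, then $G\simeq\fC_4$. The data that can be reached by flips correspond to the three invariant classes $L$ with $\iota_L\notin H$. Any two of these classes define a quartic del Pezzo surface with an action of $G$, and hence a flip.
\end{itemize}

{\em Now let $D_1'=D_2'=D'$.} Then $X_1=X_2$, and the two actions differ by a character $\eta:H\to\langle\sigma\rangle$. If $\iota_{D'}\notin H$, the datum of $\pi'$ does not depend on $\eta$. Suppose that $\iota_{D'}\in H$. We show that every $\eta$ is induced by conjugation with an automorphism preserving both pencils. Note that $H$ does not contain $\tau=\iota_D\iota_{D'}$, which is translation by the $2$-torsion point $D-D'$.

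Let $\mu=2$, and let $v\ne\tau$ be a translation of order $2$. The $2$-torsion translations act on $B'$ as $\fC_2^2$, and $\iota_D$ acts there as $\tau$. So $v$ exchanges the fixed points of $\iota_D$ on $B'$. By Lemma~\ref{lemm:lifts}(2) and symmetry, the lifts of $v$ and $\iota_{D'}$ have commutator $\sigma$. Since $H$ is $\langle\iota_{D'}\rangle$ or $\langle\iota_{D'},v\rangle$ for such a $v$, conjugation by lifts of $\langle\iota_{D'},v\rangle$ induces all characters of $H$.

Let $\mu=4$. Every nontrivial $H$-stable group of $2$-torsion translations contains $\tau$. So $H=\langle h\rangle\simeq\fC_4$, with $h^2=\iota_{D'}$. On $B'$, the elements $h$ and $\iota_D$ act as distinct commuting involutions, so $h$ exchanges the fixed points of $\iota_D$. By Lemma~\ref{lemm:lifts}(2), a lift of $\iota_D$ induces the nontrivial $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low} in degree $4$]
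By (S1), all Mori fiber spaces birational to $X$ are conic bundles of degree $4$, and their data are connected by chains of flips. By Proposition~\ref{prop:flip}, each chain reduces to at most one flip, and there are at most three data. If there is more than one, then $\mu$ is even, and $|G|$ divides $32$. The converse follows from Theorem~\ref{thm:base}.
\end{proof}

\begin{exam}
\label{exam:klein}
Let $G=N=\fC_2^2$. Fix four general points of $B$, and consider data branched at these points with $(a_1,a_2,a_3)=(0,2,2)$. The three partitions of the points into pairs give three non-isomorphic data. A flip of any of them has kernel $\fC_2$. So we obtain three non-conjugate actions.

Each has a single incompressible divisor, the double cover of $B$ branched at the four points, and $G$ acts on it in the same way in all three cases. Each has a fixed point, and $\wedge^2G^\vee\simeq\bZ/2$. So $\inc$ and $\delta_G$ do not distinguish them.
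\end{exam}

\section{Degree at least five}
\label{sect:five}

Let $T=\bG_m^2\subset\bP^1\times\bP^1$, with coordinates $z,w$. Put
$$
s:(z,w)\mapsto(w,z),\qquad\iota:(z,w)\mapsto(z^{-1},w^{-1}),\qquad W=\langle s,\iota\rangle.
$$

\begin{lemm}
\label{lemm:types}
A $G$-conic bundle of degree at least $5$ is birational to one of the following:
\begin{itemize}
\item[{\bf (L)}] a Hirzebruch surface with an invariant section;
\item[{\bf (P)}] a product $B_1\times B_2$ of two lines, where $G$ acts on each $B_i$ through a noncyclic group, with kernel $N_i\ne1$;
\item[{\bf (Q)}] $\bP^1\times\bP^1$, with $G\subset T\rtimes W$ mapping onto $W$;
\item[{\bf (S)}] $\bP^2$, with $G=\fA_4$ or $\fS_4$ permuting four points in general position.
\end{itemize}
\end{lemm}

\begin{proof}
In degree $8$, a surface without an invariant section is a product. If $G$ acts cyclically on a factor, it is of type {\bf (L)} for a suitable projection. If $G$ acts faithfully on a factor $B$, it is birational to $B\times\bP^1$ by Theorem~\ref{thm:base}.

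In degree $6$, by (S3), $X$ is the blowup of $\bP^1\times\bP^1$ at $(0,\infty)$ and $(\infty,0)$, and $\pi=zw$. Then $G\subset T\rtimes W$, and its image in $W$ contains $s$, by minimality. If the image is $\langle s\rangle$, the action is linear in $z,w$.

In degree $5$, $X$ is the blowup of $\bP^2$ at four points, and $G\subseteq\fS_4$. Unless $G=\fA_4$ or $\fS_4$, it fixes a point of $\bP^2$.

Finally, blowing up a fixed point of $\bP^2$ gives type {\bf (L)}.
\end{proof}

\subsection*{Type (L)}
The kernel $N$ is cyclic and central. If $N\ne1$, it fixes two invariant sections, with normal characters $\chi$ and $\chi^{-1}$, and the datum is determined by $N$, $B$ and $\{\chi,\chi^{-1}\}$. Points have abelian stabilizers, and the residual actions on fibers are cyclic.

If $N\ne1$ and $G/N$ is noncyclic, the two sections are therefore the only incompressible divisors, and $\inc(X)$ determines the datum. If $N\ne1$ and $G/N$ is cyclic, then $G$ acts by translations on the complement of the two sections and two fibers, so we may take $G\subset T$. In that case, and when $N=1$, we have $\inc(X)=0$.

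\subsection*{Type (P)}
Points have abelian stabilizers, and curves with nontrivial generic stabilizer are fibers of the two projections. No fiber is invariant, so no incompressible divisor is invariant.

Suppose that $\inc(X)=0$. If $b\in B_1$ is fixed by a nontrivial element of $N_2$, then $G_b$ acts cyclically on $B_2$. Since $G_b\supseteq N_1$, the group $N_1$ is cyclic, and so is $N_2$, by symmetry. Choose coordinates in which both act by multiplication. Then $G$ preserves $\{0,\infty\}$ on each factor. An element fixing $0\in B_1$ acts on $B_2$ within a cyclic group containing $N_1$, so it fixes $0\in B_2$, and conversely. After a translation, we obtain
$$
G=A\rtimes\langle\iota\rangle,\qquad A\subset T.
$$

In general, if $N_1$ is cyclic, then $G$ acts on $B_2$ by $w\mapsto c(g)w^{\varepsilon(g)}$, for a nontrivial character $\varepsilon:G/N_1\to\{\pm1\}$. A {\em twist} replaces this action by
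$$
w\mapsto\psi(g)c(g)w^{\varepsilon(g)},
$$
where $\psi$ is a $1$-cocycle of $G/N_1$ with values in $k^\times$, on which $G/N_1$ acts through $\varepsilon$. Up to isomorphism, the result depends only on the class of $\psi$ in the finite group $H^1(G/N_1,k^\times)$. We allow twists with the roles of the factors exchanged as well.

\begin{lemm}
\label{lemm:P}
Let $X$ be of type {\bf (P)}, with $\inc(X)\ne0$. The Mori fiber spaces birational to $X$ are exactly the products obtained from it by sequences of twists, and they are of type {\bf (P)}.
\end{lemm}

\begin{proof}
A twist does not change the datum of the projection to $B_1$, so it is birational to $X$. The action on each factor stays noncyclic. It cannot become faithful, since that would give $\inc(X)=0$. So twists are of type {\bf (P)}.

A link starting at $X$ exchanges the projections or is an elementary transformation, say over $B_1$. In the latter case $N_1$ is cyclic, and its two fixed sections are exchanged by $G$. The new Hirzebruch surface thus has no invariant section, and is a product $B_1\times B_2'$. Matching the fixed sections, we see that the actions on $B_2$ and $B_2'$ have the same $\varepsilon$ and agree on $N_1$. So they differ by a twist.
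\end{proof}

\begin{exam}
\label{exam:product}
Let $G\simeq\fC_2\times\fD_8$ act by
$$
\alpha:(-z,w),\qquad\beta:(z^{-1},\zeta w),\qquad\gamma:(z,w^{-1}),
$$
with $\zeta=\zeta_8$ or $\zeta_8^5$. The two actions agree on $G^+=\langle\alpha,\beta^2,\gamma\rangle\simeq\fC_2\times\fD_4$, which contains all noncyclic point stabilizers. The incompressible divisors are the lines $z=0,\infty$ and $w=0,\infty$, and their symbols do not depend on $\zeta$. So $\inc$ and all $\delta_A$ agree.

Twists over the $w$-line do not change this line. After any such twist, $G^+$ acts on $z$ by a quadratic character that is nontrivial on $\alpha$. Its kernel is $\fD_4$, so there are no twists over the $z$-line. Hence the $\fD_8$-action on the $w$-line is a birational invariant, and it distinguishes the two values of $\zeta$.
\end{exam}

\subsection*{Type (Q)}
Put $A=G\cap T$ and $T_\pm=\{(a,a^{\pm1})\}\subset T$. Let $G_+$ and $G_-$ be the preimages of $\langle s\rangle$ and $\langle s\iota\rangle$ in $G$. The substitution $w\mapsto w^{-1}$ exchanges the signs, and the pencils $zw$ and $z/w$ are invariant. If $(a,b)\in A$, then $(ab,ab)\in A$. Hence
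\begin{equation}
\label{eqn:T}
A\cap T_\pm=1\quad\Longrightarrow\quad A\subset T_\mp.
\end{equation}

If $A=1$, then after a translation $G$ is generated by $\iota$ and $(z,w)\mapsto(aw,bz)$, with $a=b=\pm1$. So $G$ fixes a point of $T$, and projection from this point leads to type {\bf (L)}.

We say that $X$ is {\em special} if $1\ne A\subset T_+$ or $1\ne A\subset T_-$, and the stabilizer of some point of $T$ maps onto $W$. By the case $A=1$, the last condition just says that $G\to W$ splits. It holds automatically when $|A|$ is odd.

\begin{lemm}
\label{lemm:special}
A special surface has an invariant incompressible divisor, and distinct invariant ones have distinct generic stabilizers. Two special surfaces with the same class $\inc$ are birational.
\end{lemm}

\begin{proof}
We may assume that $G=A\rtimes W$, where $A\subset T_+$ has order $m\ge2$. The curves with nontrivial generic stabilizer are
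\begin{itemize}
\item the diagonal $\Delta$, fixed by $s$, with residual group $\fD_m$;
\item for even $m$, the curve $z=-w$, also with residual group $\fD_m$;
\item the curves $zw=a$ with $a^m=1$, fixed by the involutions in $G_-\setminus A$, with residual group $\fC_2$ for odd $m$ and $\fC_2^2$ for even $m$.
\end{itemize}
Nonabelian point stabilizers occur only for $m\ge3$, at $(0,\infty)$ and $(\infty,0)$, and their scalars are $A\cap T_-$. This proves the first assertion.

For odd $m$, the only incompressible divisor is $\Delta$. The pencil $zw$ has $N=\langle s\rangle$ and $C=\Delta$. Its covering involution is the unique involution of $\Delta$ commuting with $\fD_m$. So $\inc$ determines the datum.

For $m=2$, the group $G\simeq\fC_2^3$ acts on the quadric $\sum x_i^2=0$ by sign changes. The action is determined by the four reflections, which generate the generic stabilizers of the four incompressible divisors.

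Let $m\ge4$ be even. The invariant incompressible divisors are $z=\pm w$, and the substitution $w\mapsto-w$ exchanges them, so either can serve as $\Delta$. The generic stabilizers of the other incompressible divisors generate $G_-\simeq\fD_m$, and $G=\langle s\rangle\times G_-$. The surface is $\Delta\times\Delta$, with $s$ exchanging the factors. An element $g\in G_-$ sends $(x,y)$ to $(gx,gy)$ if it is a rotation, and to $(gy,gx)$ otherwise. So $\inc$ determines the action.
\end{proof}

\begin{lemm}
\label{lemm:eight}
Let $|A|=2$, with $X$ not special. Then $\inc(X)=0$, and one of the following holds:
\begin{itemize}
\item $G\simeq\fC_2\times\fC_4$, no noncyclic subgroup has a fixed point, and the birational class is unique;
\item $G\simeq\fD_4$, exactly one noncyclic subgroup has a fixed point, this subgroup is isomorphic to $\fC_2^2$, and it determines the birational class.
\end{itemize}
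\end{lemm}

\begin{proof}
Here $A=\langle(-1,-1)\rangle$, and its fixed points are the four corners $\{0,\infty\}^2$, with stabilizers $G_\pm$. The elements over $\iota$ are involutions. If both $G_\pm$ were noncyclic, $G$ would be elementary abelian and $X$ special. So we may assume that $G_-\simeq\fC_4$. Then $G\simeq\fC_2\times\fC_4$ if $G_+$ is cyclic, and $G\simeq\fD_4$ otherwise. Every noncyclic subgroup contains $A$, which gives the claims on fixed points. Only involutions in $G_+\setminus A$ can fix curves, with residual group $\fC_2$. So $\inc(X)=0$.

The pencil $z/w$ has kernel $A$. Its fixed curve consists of two sections, each with stabilizer $G_+$. Since $G/A\simeq\fC_2^2$ has only one faithful action on $\bP^1$, the datum is determined by $G_+$. For $G\simeq\fC_2\times\fC_4$, the two pencils realize both cyclic subgroups of order $4$ in this role.
\end{proof}

\begin{lemm}
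\label{lemm:Q}
Let $|A|\ge3$, with $X$ not special. Then $\inc(X)\ne0$, and no incompressible divisor is invariant. Up to isomorphism, the only Mori fiber spaces birational to $X$ are $X$ and its two blowups at a pair of opposite corners.
\end{lemm}

\begin{proof}
By \eqref{eqn:T}, if $A\cap T_\pm=1$, then $A$ is a subgroup of odd order of $T_\mp$, and $X$ is special. So both $A\cap T_\pm$ are nontrivial. As $|A|\ge3$, we may assume that $A\not\subset T_+$. The stabilizer of $(0,0)$ is then nonabelian and contains the scalars $A\cap T_+$. Thus $\inc(X)\ne0$.

There are no fixed points and no invariant boundary lines. An invariant incompressible divisor would therefore be a curve meeting $T$, fixed by a central element over $s$ or $s\iota$. Then $A$ lies in $T_+$ or $T_-$. An element over $\iota$ has a fixed point in $T$ on this curve, so $X$ would be special.

Consider a link blowing up an orbit $\Sigma\subset X$. No two points of $\Sigma$ lie on a line, and by (S2) we may assume that $|\Sigma|\le5$. The group $A$ acts nontrivially on each boundary line, so $\Sigma$ is a pair of opposite corners or lies in $T$. In the latter case, $\Sigma$ is a single $A$-orbit, and its stabilizers map onto $W$. Moreover, $A$ embeds into both factors, so $A=\langle(\zeta_m,\zeta_m^j)\rangle$, with $3\le m\le5$ and $j^2\equiv1\pmod m$. Then $j\equiv\pm1$, and $X$ is special.

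Let $Y$ be the blowup of a pair of opposite corners, say with pencil $zw$ and kernel $N$. It remains to show that an elementary transformation $Y\dashrightarrow Y'$ gives $Y'\simeq Y$. If $N\not\subset A$, then $N$ is dihedral of order $2|A\cap T_-|\ge4$, and there are no elementary transformations. So let $N=A\cap T_-$.

By (S3) and Corollary~\ref{coro:r}(3), $Y'$ is a sextic del Pezzo surface, and the sections fixed by $N$ are $(-1)$-curves. Identify $Y'$ with $Y$ over $B$, matching these sections. The two actions then have the same image in $W$, the same action on $B$, and agree on $N$. So they differ by a cocycle $\psi:G/N\to T_-$.

The group $G_+/N$ fixes a point of $B$, so it is cyclic. A generator $g$ lies over $s$ and inverts $T_-$, so $\psi(g^2)=1$. Since $g^2$ generates $A/N$, the cocycle factors through $W$. Modulo a coboundary, $\psi(\iota)=1$, and then $\psi(s)=(1,1)$ or $(-1,-1)$. The second cocycle is the coboundary of $(1,-1)\in T$. So the two actions are conjugate by a translation.
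\end{proof}

\subsection*{Type (S)}
Each of the two groups has only one action of this type. For $\fA_4$, we have $\inc(X)=0$, and $\fC_2^2$ has a fixed point. For $\fS_4$, the three lines fixed by involutions in the normal subgroup $\fC_2^2$ are incompressible. No incompressible divisor is invariant, since the center is trivial.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
The conditions in (1) and (2) are necessary, as $\inc$ and $\delta_A$ are birational invariants. We replace $X$ and $X'$ by models from Lemma~\ref{lemm:types}.

(2) A model with an invariant incompressible divisor is of type {\bf (L)}, with $N\ne1$ and $G/N$ noncyclic, or is special. By Lemma~\ref{lemm:special}, the class $\inc$ tells these two cases apart. In each case it determines the birational class.

(3) The remaining models with $\inc\ne0$ are $\bP^2$ with $G=\fS_4$ and the surfaces in Lemmas~\ref{lemm:P} and \ref{lemm:Q}. These lemmas give the assertion.

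(1) If $G=A$ or $A\rtimes\langle\iota\rangle$ with $A\subset T$ cyclic, then after a monomial change of coordinates $G$ acts faithfully on $z$. So a surface with $\inc=0$ is birational to one of the following:
\begin{itemize}
\item[(a)] a conic bundle with trivial kernel;
\item[(b)] $\bP^1\times\bP^1$, with $G=A$ or $A\rtimes\langle\iota\rangle$ and $A\subset T$ noncyclic;
\item[(c)] $\bP^2$, with $G=\fA_4$;
\item[(d)] a surface from Lemma~\ref{lemm:eight}.
\end{itemize}
The determinants tell us which noncyclic abelian subgroups have fixed points. In (a) there are none, and $G$ embeds into $\PGL_2$. In (b), $A$ is the largest one and has index at most $2$; if $A\simeq\fC_2^2$, then $G$ is abelian. In (c) there is exactly one, of index $3$. Comparing with Lemma~\ref{lemm:eight}, we see that $X$ and $X'$ fall in the same case.

In case (a), Theorem~\ref{thm:base} shows that both are birational to $B\times B'$. In case (b), we may arrange that a chosen element of $G\setminus A$, if there is one, acts as $\iota$ on both surfaces. Since $\delta_A(X)=\delta_A(X')$, the two embeddings $A\subset T$ differ by an element of $\GL_2(\bZ)$, and this element commutes with $\iota$. In case (c) the action is unique, and case (d) is settled by Lemma~\ref{lemm:eight}.
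\end{proof}

\section{Intransitive actions}
\label{sect:intran}

We use two results on del Pezzo $G$-surfaces $S$ with $\rk\Pic(S)^G=1$.
\begin{itemize}
\item If no nontrivial element fixes an irrational curve, then $K_S^2\ge5$, or $K_S^2=4$ and $G\simeq\fC_3\rtimes\fC_4$ \cite[Theorem 1.2]{Pro}.
\item The action is birational to one on $\bP^2$ if $(K_S^2,G)$ is $(5,\fD_5)$ or $(6,\fS_3)$, or if $K_S^2=8$ and the subgroup preserving the rulings is cyclic \cite[Main Theorem]{PSY}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Only sufficiency needs proof. Blowing up the fixed point of $\phi_1(G)$ gives a surface $X_1$ of type {\bf (L)}, with kernel $N$ and noncyclic $G/N$. Let $X$ be a Mori fiber space for $\phi_2$, with $\inc(X)=\inc(X_1)$. No nontrivial element fixes an irrational curve on $X$. There are two cases:
\begin{itemize}
\item[(I)] $N\ne1$. Then $X$ has two invariant incompressible divisors, both with generic stabilizer $N$.
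\item[(II)] $N=1$. Then $G\subset\GL_2$ contains no nontrivial scalars, so $G\simeq\fD_n$ with $n\ge3$ odd, and $\inc(X)=0$.
\end{itemize}

We first show that $X$ is birational to a conic bundle. Suppose that it is a del Pezzo surface of invariant Picard rank one.

In case (I), we have $K_X^2\ge4$. The two divisors cannot both be curves on $X$, because they would meet, while the fixed locus of $N$ is smooth. So $G$ fixes a point $p$.
\begin{itemize}
\item If $K_X^2\ge8$, projection from $p$ leads to a conic bundle, directly or through an intransitive action on $\bP^2$.
\item If $K_X^2=4$, then $p$ lies on no line, since invariant divisors are multiples of $-K_X$. Its blowup is a conic bundle.
\item If $K_X^2=5$, then $G\subset\fS_5$ is nonabelian, has nontrivial center, and has order divisible by $5$. There is no such group.
\item If $K_X^2=6$, there are no invariant smooth rational curves, so $G$ has two fixed points. They lie in the open torus, so $G$ embeds into $\fD_6$. Being nonabelian with nontrivial center, $G$ equals $\fD_6$. But this group has only one fixed point in the torus.
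\end{itemize}

In case (II), we have $K_X^2\ge5$. In degree $5$, $G\simeq\fD_5$. In degree $6$, the group $G$ acts on the hexagon of lines through $\fS_3$. Every automorphism inducing a rotation of order $3$ of the hexagon has order $3$, so $n=3$. In degree $8$, the subgroup preserving the rulings is $\fC_n$. So $X$ is birational to $\bP^2$. Every action of $\fD_n$ on $\bP^2$ is intransitive, as $n$ is odd. Hence $X$ is birational to a conic bundle.

We may now assume that $X$ is a conic bundle, with kernel $M$. Suppose that $K_X^2\le4$. As all fixed curves are rational, Corollary~\ref{coro:r} shows that $M$ is cyclic of even order and $G/M$ is noncyclic. In case (II), $G$ has no such normal subgroup. In case (I), $G$ has no fixed point on the base, so the two invariant divisors are components of the fixed curve of $M$. This contradicts Corollary~\ref{coro:r}(3).

Thus $K_X^2\ge5$. We conclude by Theorem~\ref{thm:high}(2) in case (I). In case (II) we apply Theorem~\ref{thm:high}(1), noting that $G$ has no noncyclic abelian subgroups.
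\end{proof}

\end{document}
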